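\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Pd}[1]{\mathsf{P}_{#1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bool}{\{0,1\}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\textsf{NP}}
\newcommand{\sat}{\textsc{E3-Sat}}

\begin{document}
\title{$2^{(\log N)^{1-o(1)}}$ Hardness for Hypergraph Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that coloring a $2$-colorable $7$-uniform hypergraph on $N$ vertices
with $2^{(\log N)^{1-o(1)}}$ colors is quasi-\np-hard, and that the same holds
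for every larger constant uniformity. The exponent $1$ is best possible. The
previous bound, obtained by Huang for $8$-uniform hypergraphs following Khot and
Saket and Varma, had exponent $1/10$. For $2$-colorable $4$-uniform hypergraphs,
where the known hardness was below $\log N$ colors, we prove hardness for
$2^{(\log N)^{1/3-o(1)}}$ colors.

Earlier reductions tell assignments from superpositions of assignments by the
rank of a matrix. Our main reduction uses instead the Hamming weight of a short
vector, indexed by the cells of a random low-degree partition of the Boolean
cube. A linear proof system with three provers certifies this vector. The
construction needs neither the PCP theorem nor parallel repetition. Its only
substantial external ingredient is the line-point low-degree test.
\end{abstract}

\section{Introduction}

The edges of an $r$-uniform hypergraph $H$ are $r$-element sets of vertices. A
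set of vertices is \emph{independent} if it contains no edge, and its
\emph{fractional size} is its cardinality divided by the number $N$ of vertices.
A coloring of $H$ is a partition of the vertices into independent sets. Thus, if
all independent sets have fractional size less than $\delta$, more than
$1/\delta$ colors are needed. We call a problem \emph{quasi-\np-hard} if \sat{}
on $n$ variables reduces to it deterministically in time $2^{(\log n)^{O(1)}}$.

For $r\ge3$, the known efficient algorithms for $2$-colorable $r$-uniform
hypergraphs use $N^{\Omega(1)}$ colors; see for instance \cite{KNS}. Guruswami,
H{\aa}stad and Sudan \cite{GHS} showed that no constant number of colors can be
achieved for $r=4$ unless $\textsf{P}=\np$, and Dinur, Regev and Smyth
\cite{DRS} extended this to $r=3$. For $r=4$, Saket \cite{Saket} proved
quasi-\np-hardness for $(\log N)^{\Omega(1)}$ colors, and Bhangale
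\cite{Bhangale} for $(\log N)^{1-o(1)}$ colors. For $r=3$, Bhangale, Krishna
Priya and Rubin-Toles \cite{BKR} recently reached $(\log N)^{\Omega(1)}$ colors.

Bounds beyond polylogarithmic have required larger uniformity. Building on Dinur
and Guruswami \cite{DG}, Guruswami, Harsha, H{\aa}stad, Srinivasan and Varma
\cite{GHHSV} obtained $2^{2^{\Omega(\sqrt{\log\log N})}}$ colors for $r=8$. Khot
and Saket \cite{KS} obtained $2^{(\log N)^{\Omega(1)}}$ colors for $r=12$. Varma
\cite{Varma} reduced the uniformity in their result to $8$, and to $4$ for
$4$-colorable hypergraphs. The best bound we know of is Huang's
$2^{(\log N)^{1/10-o(1)}}$ for $r=8$ \cite{Huang}.\footnote{An early version of
\cite{Huang} stated the exponent $1/4$, which was later revised. The source file
of \cite{Huang} also mentions an extension to $r=6$ by Khot, Saket and
Thiruvenkatachari, of which we know no published version. Both of our theorems
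improve on these statements as well.} The exponent $1-o(1)$ was known only
without perfect completeness: Khot and Saket \cite{KSalmost} proved it for
independent sets in \emph{almost} $2$-colorable $4$-uniform hypergraphs.

Our main result reaches this exponent for $2$-colorable hypergraphs.

\begin{theorem}\label{thm:main}
For all constants $r\ge7$ and $\eta>0$, it is quasi-\np-hard to color a
$2$-colorable $r$-uniform hypergraph on $N$ vertices with
$2^{(\log N)^{1-\eta}}$ colors.
\end{theorem}

Since $N$ colors always suffice, no exponent larger than $1$ is possible. The
same tools give a smaller exponent down to uniformity $4$.

\begin{theorem}\label{thm:four}
For all constants $r\ge4$ and $\eta>0$, it is quasi-\np-hard to color a
$2$-colorable $r$-uniform hypergraph on $N$ vertices with
$2^{(\log N)^{1/3-\eta}}$ colors.
\end{theorem}

In both theorems it is even hard to find an independent set of the corresponding
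fractional size. We do not obtain hardness for $N^{\Omega(1)}$ colors, and our
methods say nothing about $r=3$.

\subsection{Proof Overview}

Suppose we want to exclude independent sets of fractional size $2^{-k}$, where
$k$ is a large power of $\log n$. Our vertices are low-degree polynomials over
$\F_2$ in the variables of the formula, grouped into linear spaces called
\emph{tables}. A satisfying assignment colors each polynomial by its value. To
prove Theorem~\ref{thm:main}, we must keep both the dimension of a table and the
logarithm of the number of tables at $k(\log n)^{O(1)}$.

A linear test cannot tell an assignment from a \emph{pseudo-assignment}, that
is, a linear functional that vanishes on low-degree multiples of the clauses.
The tests of \cite{GHHSV,Varma,Huang} therefore add two noise polynomials, of
the form $xy$ and $(x+1)y'$, which no assignment makes nonzero simultaneously.
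In the quadratic code this noise damps a Fourier character by a factor
exponentially small in its rank. Detecting rank $k$ already costs tables of
dimension about $k^2$.

We keep the two disjointly supported noise terms, but measure something cheaper
than rank. Each table contains $\lambda=O(k)$ polynomials $p_1,\dots,p_\lambda$
with disjoint supports, determined by a random seed $h$. An assignment makes at
most one of them nonzero. In Section~\ref{sec:split} we show that if the formula
is unsatisfiable, then any fixed pseudo-assignment $\psi$ with $\psi(1)=1$ is
nonzero on a constant fraction of them, except with probability
$2^{-\Omega(\lambda)}$ over $h$. The noise is supported on the $p_j$ only. The
rest of the table carries no noise and is never multiplied by anything.

The purpose of the rest of the table is to certify that the values on the $p_j$
come from a short list of pseudo-assignments \emph{that does not depend on $h$}.
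Section~\ref{sec:outer} does this by a linear sum-check over a field of size
$2^{k(\log n)^{O(1)}}$. A table is compared with two others. One of them shares
the seed $h$ and checks the sum-check proof. The other has an independent seed
and fixes the list. Each comparison uses two vertices and the noisy table uses
three, which gives uniformity $7$ in Section~\ref{sec:seven}.

With four vertices there is room for only one comparison, so in
Section~\ref{sec:four} we return to rank. The test there has the shape of the
set-splitting tests of H{\aa}stad \cite{Hastad} and Saket \cite{Saket}. The
analysis in \cite{Saket} uses reverse hypercontractivity on the long code; we
replace this step by two applications of the inequality
$\Pr[x\in A,\,x+F\in A]\ge\mu(A)^2$ for $F$ uniform in a subspace.

Several other ingredients are borrowed. Pseudo-assignments, ruled surfaces, and
decoding from the column space of a matrix come from Khot and Saket \cite{KS}.
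Guruswami, Ren and Tang \cite{GRT} proved that degree $O(\log k)$ forces the
moment matrix of a pseudo-assignment to have rank above $k$.
Lemma~\ref{lem:split} is a localized bound of this kind, with a direct proof.
Our proof format combines the sum-check \cite{LFKN}, written as a statement
about a remainder as in \cite{Aurora}, with the usual certificate for vanishing
on a cube \cite{BS}.

\section{Preliminaries}

Logarithms are to base $2$. Throughout, $\phi$ is an \sat{} instance on
variables $X_1,\dots,X_n$, the number $n$ is sufficiently large, and $k$ is an
integer with $\log n\le k\le n$.

\subsection{Fourier Analysis and Small-Bias Sets}

Let $V$ be a finite $\F_2$-vector space with dual $V^*$. For $\alpha\in V^*$ and
$A,B:V\to\mathbb{R}$, put $\chi_\alpha(x)=(-1)^{\alpha(x)}$,
$\widehat A(\alpha)=\E_x[A(x)\chi_\alpha(x)]$, and
\[
(A*B)(F)=\E_x[A(x)B(x+F)]=\sum_\alpha\widehat A(\alpha)\widehat B(\alpha)\chi_\alpha(F).
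\]
We identify a set $A\subseteq V$ with its indicator and write $\mu(A)$ for its
density. For a subspace $U\subseteq V$ and $\gamma\in U^*$,
\begin{equation}\label{eq:proj}
\E_{F\in U}\bigl[\chi_\gamma(F)(A*A)(F)\bigr]=\sum_{\beta:\,\beta|_U=\gamma}\widehat A(\beta)^2 .
\end{equation}
In particular, $\E_{F\in U}(A*A)(F)\ge\mu(A)^2$. A \emph{spectral sample} from a
set $A$ is a random $\beta\in V^*$ that takes each value with probability at
least $\widehat A(\beta)^2$. It exists by Parseval's identity.

A multiset in $V$ is \emph{$\eta$-biased} if every nontrivial character has
average at most $\eta$ on it in absolute value. One of size
$O((\dim V/\eta)^2)$ can be built in time polynomial in that bound \cite{AGHP}.
If $y$ is drawn from such a multiset and $\Lambda:V\to\F_2^j$ is linear and
onto, then Fourier inversion shows that $\Lambda(y)$ takes any given value with
probability at most $2^{-j}+\eta$. For $\eta=1/4$, a nonzero linear functional
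takes the value $1$ with probability at least $3/8$.

We use the following case of the Azuma--Hoeffding inequality. If each of $T$
trials succeeds with probability at least $3/8$ given the earlier ones, then
\begin{equation}\label{eq:hoeffding}
\Pr[\text{at most $T/4$ trials succeed}]\le\exp(-T/32)\le2^{-T/32}.
\end{equation}

\subsection{The Low-Degree Test}

A \emph{lines table} of degree $d$ assigns to each line $\ell$ in $\F_q^{m'}$ a
polynomial function $P_\ell$ on $\ell$ of degree at most $d$. Below, $\ell$ is a
uniform line and $z$ is a uniform point on it. The next statement is the
multivariate theorem of Harsha, Kumar, Saptharishi and Sudan \cite{HKSS}, with
their parameter $\eps_0$ set to $\eps/2$. It strengthens a theorem of Arora and
Sudan \cite{AS}.

\begin{theorem}[\cite{HKSS}]\label{thm:ldt}
There is an absolute constant $c_0$ with the following property. Let
$m',d\ge1$ and $0<\eps<1$, and let $\F_q$ be a finite field with
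$q>d(2/\eps)^{c_0}$. If $g:\F_q^{m'}\to\F_q$ and a lines table of degree $d$
satisfy $\Pr_{\ell,z}[P_\ell(z)=g(z)]\ge\eps$, then some polynomial of total
degree at most $d$ agrees with $g$ on at least an $\eps/2$ fraction of the
points.
\end{theorem}

Let $\cL(g)$ be the set of polynomials of total degree at most $d$ that agree
with $g$ on at least an $\eps/4$ fraction of the points. Let $Z(g)$ be the set
of points where $g$ agrees with some member of $\cL(g)$. We include the standard
derivation of a list-decoding statement.

\begin{lemma}\label{lem:list}
Suppose in addition that $q\ge100d/\eps^2$. Then $|\cL(g)|\le8/\eps$, and every
lines table of degree $d$ satisfies
$\Pr_{\ell,z}[P_\ell(z)=g(z)\text{ and }z\notin Z(g)]<\eps$.
\end{lemma}
\begin{proof}
By the Schwartz--Zippel lemma, two members of $\cL(g)$ agree on at most a $d/q$
fraction of the points. If there were $J=\lceil8/\eps\rceil\le9/\eps$ members,
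inclusion--exclusion would give $1\ge J\eps/4-J^2d/(2q)>1$.

Define $g'(z)=z_1^{d+1}$ on $Z(g)$ and $g'=g$ elsewhere. Let $Q$ have degree at
most $d$. The points of $Z(g)$ where $Q=g'$ have density at most
$(d+1)/q<\eps/4$. The points outside $Z(g)$ where $Q=g'$ have density $0$ if
$Q\in\cL(g)$, and less than $\eps/4$ otherwise. Theorem~\ref{thm:ldt} therefore
gives $\Pr[P_\ell(z)=g'(z)]<\eps$.
\end{proof}

\subsection{From Tests to Hypergraphs}

A \emph{test} consists of $\F_2$-spaces $(W_v)_{v\in\cV}$, called tables, and a
distribution on tuples of \emph{positions} $(v,x)$ with $x\in W_v$. A
\emph{query tuple} is a tuple in the support. Its entries need not be distinct.
A family of sets $A_v\subseteq W_v$ is \emph{independent} if no query tuple has
all of its entries in $\{(v,x):x\in A_v\}$.

\begin{lemma}\label{lem:hyper}
Suppose query tuples have length at most $r$, and let
$\Delta\ge\max(k+r,\max_v\dim W_v)$ be an integer. From the list of query tuples
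one can build, in time $N^{O(r)}$, an $r$-uniform hypergraph $H$ on
$N=|\cV|2^\Delta$ vertices with the following properties.
\begin{itemize}
\item If the positions have a $2$-coloring with no monochromatic query tuple,
then $H$ is $2$-colorable.
\item If $H$ has an independent set of fractional size at least $2^{-k}$, then
there is an independent family with $\E_{v\in\cV}\mu(A_v)\ge2^{-k}$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $2^{\Delta-\dim W_v}$ copies of each position $(v,x)$. A set of $r$ copies
is an edge if, for some query tuple, it contains a copy of each entry. The first
claim follows by giving each copy the color of its position. For the second, let
$I$ be the independent set and let $A_v$ consist of those $x$ for which $(v,x)$
has a copy in $I$. Then $\E_v\mu(A_v)\ge2^{-k}$. If the family contained a query
tuple, we could choose a copy in $I$ of each distinct entry and extend these to
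an edge inside $I$, because $|I|\ge2^{\Delta-k}\ge r$.
\end{proof}

\section{Splitting Pseudo-Assignments}\label{sec:split}

Let $\Pd{D}$ be the space of functions $\bool^n\to\F_2$ of degree at most $D$.
For a clause $C$ of $\phi$, let $f_C\in\Pd3$ be the indicator that $C$ is
violated.

\begin{definition}
Let $\cM_D$ be the quotient of $\Pd D$ by the span of all $f_Cg$, where $C$ is a
clause and $g\in\Pd{D-3}$. A \emph{pseudo-assignment of degree $D$} is a linear
functional $\psi$ on $\cM_D$, which we also regard as a functional on $\Pd D$. A
linear functional is \emph{odd} if it takes the value $1$ on the constant
function $1$.
\end{definition}

If $a$ satisfies $\phi$, then $g\mapsto g(a)$ is an odd pseudo-assignment. In
particular, $x(a)$ is well defined for $x\in\cM_D$. When $\psi$ is fixed, we
call $g\in\Pd D$ \emph{live} if $\psi(g)=1$.

\begin{lemma}\label{lem:split}
Suppose $\phi$ is unsatisfiable and $\psi$ is a pseudo-assignment of degree
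$D\ge j+4e$. For every live $g\in\Pd j$ there are live functions
$g_1,\dots,g_{2^e}\in\Pd{j+3e}$, all supported inside the support of $g$, such
that the linear map
\[
\Pd e\to\F_2^{2^e},\qquad y\mapsto\bigl(\psi(yg_1),\dots,\psi(yg_{2^e})\bigr)
\]
is onto.
\end{lemma}
\begin{proof}
Let $g'\in\Pd{D-3}$ be live. We claim that there are a variable $X_i$ and
$p,p'\in\Pd2$ such that $g'X_ip$ and $g'(X_i+1)p'$ are both live. If not, then
for each $i$ there is a bit $a_i$ with $\psi(g'(X_i+a_i)p)=0$ for all
$p\in\Pd2$. The assignment $a=(a_1,\dots,a_n)$ violates some clause $C$.
Expanding $f_C$ around $a$ gives $f_C=1+\sum_i(X_i+a_i)p_i$ with $p_i\in\Pd2$.
Hence $0=\psi(g'f_C)=\psi(g')$, a contradiction.

Apply the claim to $g$, then to both resulting functions, and so on for $e$
rounds. This produces a complete decision tree of depth $e$ and, for each leaf
$i$, a live multiple $g_i\in\Pd{j+3e}$ of $g$ supported on the inputs that reach
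that leaf. The indicator $y_i$ of leaf $i$ lies in $\Pd e$. We have
$y_ig_i=g_i$ and $y_ig_{i'}=0$ for $i'\ne i$, so $y_i$ is mapped to the $i$-th
unit vector.
\end{proof}

The tree in this proof depends on $\psi$. We now show that a random partition,
chosen without knowing $\psi$, does as well.

Let $\lambda=2^e\ge16$ and $D=5e^2$, and identify $[\lambda]$ with $\bool^e$. A
\emph{seed} $h$ consists of the following independent choices:
\begin{itemize}
\item $y_1,\dots,y_e$, drawn from a $2^{-\lambda}$-biased multiset in $\Pd e$;
\item $y'_j$ for each $j\in[\lambda]$, drawn from a $1/4$-biased multiset in
$\Pd{4e^2}$.
\end{itemize}
There are $2^{O(\lambda e^2\log n)}$ seeds, counted with multiplicity. The seed
defines
\[
p_j=y'_j\prod_{i=1}^e(y_i+j_i+1)\in\Pd D\qquad(j\in[\lambda]).
\]
The product over $i$ is the indicator of the cell
$\{y_1=j_1,\dots,y_e=j_e\}$, so the $p_j$ have pairwise disjoint supports. For a
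functional $\beta$ defined on all the $p_j$, let
$\wt_h(\beta)=|\{j:\beta(p_j)=1\}|$.

\begin{theorem}\label{thm:weight}
If $\phi$ is unsatisfiable, then every odd pseudo-assignment $\psi$ of degree
$5e^2$ satisfies $\Pr_h[\wt_h(\psi)\le\lambda/4]\le2\cdot2^{-\lambda/32}$.
\end{theorem}
\begin{proof}
Say that level $i$ is \emph{good} if each of the $2^i$ cells defined by
$y_1,\dots,y_i$ contains the support of a live function in $\Pd{4ei}$. Level $0$
is good because $\psi$ is odd.

Fix $y_1,\dots,y_i$, with $i<e$, so that level $i$ is good. Take a cell and its
live function $g$, and let $g_1,\dots,g_\lambda$ be given by
Lemma~\ref{lem:split}. For each $j$, exactly one of $y_{i+1}g_j$ and
$(y_{i+1}+1)g_j$ is live, and both lie in $\Pd{4e(i+1)}$. So both halves of the
cell receive a live function unless the vector $(\psi(y_{i+1}g_j))_j$ is all
zeros or all ones. This has probability at most
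$2(2^{-\lambda}+2^{-\lambda})$. There are fewer than $\lambda$ cells on levels
$0,\dots,e-1$ together. Hence level $e$ is good except with probability
$4\lambda2^{-\lambda}\le2^{-\lambda/32}$.

Suppose level $e$ is good. For each $j$, the value $\psi(p_j)$ is a linear
function of $y'_j\in\Pd{4e^2}$. This function is nonzero, since it equals $1$ at
the live function of cell $j$. The events $\psi(p_j)=1$ are thus independent and
have probability at least $3/8$ each. Now apply \eqref{eq:hoeffding}.
\end{proof}

\section{Linear Proofs over a Large Field}\label{sec:outer}

This section constructs the outer verifier for both reductions. Fix $D$, write
$\cM=\cM_D$, and let $m\ge1$ satisfy $2^m\ge\dim\cM$. Let $T\ge0$ be an integer,
and put
\[
t=2m+3,\qquad d=3m,\qquad\eps=2^{-10k},\qquad L=8/\eps .
\]
Let $q$ be a power of $2$ such that
\begin{equation}\label{eq:q}
q>\max\bigl\{d(2/\eps)^{c_0},\ 100\,d(T+2)L^t/\eps\bigr\}.
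\end{equation}
Then Lemma~\ref{lem:list} applies to functions on $\F_q^{2m}$ and gives lists of
size at most $L$.

Fix an $\F_2$-basis $\theta_0=1,\theta_1,\theta_2,\dots$ of $\F_q$. The
\emph{bits} of an element $\sum_jx_j\otimes\theta_j$ of $\cM\otimes\F_q$ are the
elements $x_j\in\cM$. A functional $\beta$ that is defined on these bits maps
the element to $\sum_j\beta(x_j)\theta_j\in\F_q$.

\subsection{The Proof Format}

Fix a basis $(\mathbf b_u)_{u\in\mathcal B}$ of $\cM$, indexed by a set
$\mathcal B\subseteq\bool^m$. A \emph{query polynomial} is a multilinear
polynomial $E(\tau)$ in $\tau=(\tau_1,\dots,\tau_m)$ with coefficients in
$\cM\otimes\F_q$. Write $E(\tau)=\sum_{u\in\mathcal B}C_u(\tau)\mathbf b_u$. Let
$C(\tau,\xi)$ be the multilinear polynomial in $2m$ variables with
$C(\tau,u)=C_u(\tau)$ for $u\in\mathcal B$ and $C(\tau,u)=0$ for the other
$u\in\bool^m$.

\begin{definition}
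A \emph{proof} is a tuple $\Pi=(M,P,R,Q_1,\dots,Q_m,Q'_1,\dots,Q'_m)$ of $t$
polynomials in $\F_q[\tau,\xi]$, each of total degree at most $d$. It is
\emph{valid} for $E$ if $M$ does not involve $\tau$, $P$ does not involve $\xi$,
$R$ has total degree less than $m$ in $\xi$, and
\begin{align}
M^2+M&=\sum_{i=1}^m(\xi_i^2+\xi_i)Q'_i,\label{eq:bool}\\
CM&=P\,\xi_1\cdots\xi_m+R+\sum_{i=1}^m(\xi_i^2+\xi_i)Q_i.\label{eq:sum}
\end{align}
\end{definition}

In a valid proof, \eqref{eq:bool} forces $M$ to take values in $\F_2$ on
$\bool^m$. So $M$ defines a pseudo-assignment $\psi_M$ by
$\psi_M(\mathbf b_u)=M(u)$. Note that $\psi_M$ depends only on $M$, not on $E$.

\begin{lemma}\label{lem:proof}
Every proof valid for $E$ satisfies $P(\tau)=\psi_M(E(\tau))$. Conversely, there
is an $\F_2$-linear map $\psi\mapsto\Pi_{E,\psi}$ from pseudo-assignments to
valid proofs, whose first component $M$ does not depend on $E$ and satisfies
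$\psi_M=\psi$. The map is computable in time $2^{O(m)}(\log q)^{O(1)}$.
\end{lemma}
\begin{proof}
Sum \eqref{eq:sum} over $\xi\in\bool^m$. The left side becomes
$\psi_M(E(\tau))$. Each monomial of $R$ misses some $\xi_i$ and so sums to zero
in characteristic $2$. The right side therefore becomes $P(\tau)$.

Given $\psi$, let $M(\xi)$ be multilinear, equal to $\psi(\mathbf b_u)$ at
$u\in\mathcal B$ and to $0$ on the rest of the cube. Divide $M^2+M$ and $CM$ by
the polynomials $\xi_i^2+\xi_i$. This does not increase total degrees, which are
at most $3m$. The first remainder is $0$. The second is multilinear in $\xi$,
and so has the form $P(\tau)\xi_1\cdots\xi_m+R$ required in \eqref{eq:sum}.
Since squaring is additive, the valid proofs form an $\F_2$-space. We may thus
carry out this construction on a basis of $\cM^*$ and extend linearly.
\end{proof}

\subsection{Surfaces and Tables}

Fix distinct $\zeta_0,\dots,\zeta_T\in\F_q$. Suppose we are given \emph{marked
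points} $z_1,\dots,z_T\in\F_q^{2m}$. A \emph{random surface} $\Gamma$ through
them is specified by uniform $z_0\in\F_q^{2m}$ and $w_1,w_2\in\F_q^m$. It is the
map
\[
\Gamma(s_0,s_1,s_2)=\omega(s_0)+(s_1w_1,\,s_2w_2),
\]
where $\omega$ is the curve of degree at most $T$ with $\omega(\zeta_i)=z_i$ for
$0\le i\le T$. A \emph{random point} of $\Gamma$ is $z=\Gamma(s_0,s_1,s_2)$,
with $s_0$ uniform in $\F_q\setminus\{\zeta_1,\dots,\zeta_T\}$ and $s_1,s_2$
uniform in $\F_q$. For such $s_0$, the coefficient of $z_0$ in $\omega(s_0)$ is
nonzero. Hence $(z,w_1,w_2)$ is uniform in $\F_q^{4m}$, whatever the marked
points are.

For $z\in\F_q^{2m}$, each of the $t\log q$ binary coordinates of
$\Pi_{E,\psi}(z)$ is linear in $\psi$. So it equals $\psi(x)$ for a unique
$x\in\cM$. We define three subspaces of $\cM$.
\begin{itemize}
\item $U_E(z)$ is the span of these $t\log q$ elements.
\item $U(z)\subseteq U_E(z)$ is the span of those that come from the first
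component. It does not depend on $E$.
\item $V_E(\Gamma)$ is the sum of $U_E(z)$ over all $z$ in the image of
$\Gamma$.
\end{itemize}
By Lemma~\ref{lem:proof}, $U_E(\tau,\xi)$ contains the bits of $E(\tau)$.

A functional $\gamma$ on $U_E(z)$ determines the vector
$\Pi_{E,\psi}(z)\in\F_q^t$, where $\psi$ is any extension of $\gamma$ to $\cM$.
We call this vector the \emph{value} of $\gamma$ at $z$. Its first coordinate
depends only on $\gamma|_{U(z)}$. In the same way, a functional $\beta$ on
$V_E(\Gamma)$ determines, and is determined by, the tuple of trivariate
polynomials $\Pi_{E,\psi}\circ\Gamma$. Counting their coefficients gives
\begin{equation}\label{eq:dim}
\dim V_E(\Gamma)\le t(dT+1)(d+1)^2\log q .
\end{equation}
We say that a valid proof $\Pi$ \emph{explains} $\beta$ if this tuple equals
$\Pi\circ\Gamma$. For a given $\Gamma$, each $\Pi$ explains at most one $\beta$.
If $\Pi=(M,\dots)$ explains $\beta$, then comparing second components gives
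\begin{equation}\label{eq:explain}
\beta(E(\tau))=\psi_M(E(\tau))\qquad\text{for all $(\tau,\xi)$ in the image of $\Gamma$.}
\end{equation}

\subsection{Decoding}

For $f=(f_1,\dots,f_t):\F_q^{2m}\to\F_q^t$, let $\cL_E(f)$ be the set of proofs
in $\cL(f_1)\times\dots\times\cL(f_t)$ that are valid for $E$. It has at most
$L^t$ elements.

\begin{theorem}\label{thm:decode}
Fix $E$, $f$ and the marked points, and assign to every surface $\Gamma$ a
functional $\beta_\Gamma\in V_E(\Gamma)^*$. For a random surface $\Gamma$ and a
random point $z$ of it, the probability that $\beta_\Gamma$ has value $f(z)$ at
$z$, but is explained by no member of $\cL_E(f)$, is at most $3t\eps$.
\end{theorem}

By averaging, the bound also holds when the marked points are random and
$\beta_\Gamma$ is chosen at random, independently of $z$ given $\Gamma$.

\begin{proof}
Let $\Pi_\Gamma=\Pi_{E,\psi}$ for some extension $\psi$ of $\beta_\Gamma$, and
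let $\cL^\times=\prod_i\cL(f_i)$. We bound the probability of three bad events.

\emph{First event: for some $i$, the $i$-th component of $\Pi_\Gamma$ equals
$f_i$ at $z$, and $z\notin Z(f_i)$.} Except with probability $q^{-2m}\le\eps$,
the direction $(w_1,w_2)$ is nonzero. Condition on this, and let $\ell$ be the
line through $z$ in that direction. It is a uniform line. Adding the same scalar
to $s_1$ and $s_2$ preserves their distribution, fixes $\Gamma$ and $\ell$, and
moves $z$ along $\ell$. Therefore $z$ is uniform on $\ell$ given
$(\Gamma,\ell)$. Define a random lines table as follows: for each $\ell$, sample
$\Gamma$ conditioned on $\ell$, and restrict the $i$-th component of
$\Pi_\Gamma$ to $\ell$. Lemma~\ref{lem:list} applies to every outcome. Summing
over $i$, the event has probability at most $(t+1)\eps$.

\emph{Second event: some $\Pi\in\cL^\times$ has $\Pi(z)=\Pi_\Gamma(z)$ but
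$\Pi\circ\Gamma\ne\Pi_\Gamma\circ\Gamma$.} These trivariate polynomials have
total degree at most $d(T+1)$, and $s_0$ ranges over at least $q/2$ values. By
the Schwartz--Zippel lemma, the event has probability at most
$L^t\cdot2d(T+1)/q$.

\emph{Third event: some invalid $\Pi\in\cL^\times$ has
$\Pi\circ\Gamma=\Pi_\Gamma\circ\Gamma$.} Fix an invalid $\Pi$ and write
$z_0=(\tau,\xi)$. If the equality holds, then $\Pi$ agrees with a valid proof on
all points $(\tau+s_1w_1,\xi+s_2w_2)$. Consequently, all of the following vanish
at $(\tau,\xi,w_1,w_2)$:
\begin{itemize}
\item the difference between the two sides of \eqref{eq:bool}, and likewise of
\eqref{eq:sum};
\item $M(\tau+w_1,\xi)-M(\tau,\xi)$ and $P(\tau,\xi+w_2)-P(\tau,\xi)$;
\item the coefficient of $s^j$ in $R(\tau,\xi+sw_2)$, for each $j\ge m$.
\end{itemize}
These are polynomials in $(\tau,\xi,w_1,w_2)$ of degree at most $2d$, and since
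$\Pi$ is invalid, one of them is nonzero. (In the last case take $j=\deg_\xi R$.
The coefficient is then the part of $R$ of degree $j$ in $\xi$, evaluated at
$(\tau,w_2)$.) So the event has probability at most $L^t\cdot2d/q$.

By \eqref{eq:q}, the three probabilities sum to at most $(t+2)\eps\le3t\eps$.
Suppose none of the events occurs and $\Pi_\Gamma(z)=f(z)$. As the first does
not occur, some $\Pi\in\cL^\times$ has $\Pi(z)=f(z)$. As the second does not
occur, $\Pi\circ\Gamma=\Pi_\Gamma\circ\Gamma$. As the third does not occur,
$\Pi$ is valid.
\end{proof}

\section{Hardness for $7$-Uniform Hypergraphs}\label{sec:seven}

\begin{theorem}\label{thm:seven}
There is a constant $c$ such that, for every fixed $r\ge7$, a deterministic
reduction maps $(\phi,k)$ to an $r$-uniform hypergraph $H$ with the following
properties.
\begin{itemize}
\item The running time and the number of vertices are at most $2^{k(\log n)^c}$.
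\item If $\phi$ is satisfiable, then $H$ is $2$-colorable.
\item If $\phi$ is unsatisfiable, then every independent set of $H$ has
fractional size less than $2^{-k}$.
\end{itemize}
\end{theorem}

To deduce Theorem~\ref{thm:main}, take $k=\lceil(\log n)^b\rceil$ for a large
constant $b$. The reduction is then quasi-polynomial and
$\log N\le k^{1+c/b}$. In the unsatisfiable case, more than
$2^k\ge2^{(\log N)^{1-c/b}}$ colors are needed.

We now describe the reduction. Let $\lambda=2^e$ be the least power of $2$ with
$\lambda\ge704k$. This choice ensures that
\begin{equation}\label{eq:lambda}
L\cdot2\cdot2^{-\lambda/32}\le\eps\qquad\text{and}\qquad2^{-\lambda/8}\le\eps .
\end{equation}
Use Section~\ref{sec:outer} with $D=5e^2$, $m=D\lceil\log(n+1)\rceil$ and $T=0$.
Let $q$ be the least power of $2$ satisfying \eqref{eq:q} and $\log q>\lambda$.
Then $m=O(\log^3n)$ and $\log q=O(mk)$.

For a seed $h$ as in Section~\ref{sec:split}, take the constant query polynomial
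\[
E_h=1\otimes\theta_0+\sum_{j=1}^\lambda p_j\otimes\theta_j ,
\]
and write $U_h(z)=U_{E_h}(z)$. There is one table $V_v=V_{E_h}(\Gamma)$ for each
pair $v=(h,\Gamma)$. It contains $1,p_1,\dots,p_\lambda$. The test is as
follows.
\begin{enumerate}
\item Pick $v=(h,\Gamma)$ uniformly, and a random point $z$ of $\Gamma$.
\item Independently pick $\Gamma_1$ and $\Gamma_2$ from the distribution of
$\Gamma$ conditioned on $z$, and a fresh uniform seed $h_1$. Put
$v_1=(h_1,\Gamma_1)$ and $v_2=(h,\Gamma_2)$.
\item Pick uniform $F_1\in U(z)$, $F_2\in U_h(z)$, $x\in V_v$, $x_1\in V_{v_1}$
and $x_2\in V_{v_2}$.
\item Pick a uniform subset $J\subseteq[\lambda]$, and then uniform
$\eta\in\spn\{p_j:j\in J\}$ and $\eta'\in\spn\{p_j:j\notin J\}$. Here the $p_j$
are those of $h$.
\item Query the seven positions
\[
\begin{array}{lll}
(v,\,x+\eta), & (v,\,x+\eta'), & (v,\,x+F_1+F_2+1),\\
(v_1,\,x_1), & (v_1,\,x_1+F_1),\\
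(v_2,\,x_2), & (v_2,\,x_2+F_2).
\end{array}
\]
\end{enumerate}
The positions are well defined because $U(z)\subseteq V_{v_1}$ and
$U(z)\subseteq U_h(z)\subseteq V_v\cap V_{v_2}$.

There are $2^{O(\lambda e^2\log n)}q^{4m}$ tables, and by \eqref{eq:dim} each has
dimension $O(m^4k)$. All query tuples can be listed in time
$2^{k(\log n)^{O(1)}}$. Let $H$ be the hypergraph given by
Lemma~\ref{lem:hyper}. It has the required size.

\subsection{Completeness}

Let $a$ satisfy $\phi$, and give the position $(v,x)$ the color $x(a)$. Suppose
all seven queries have the same color. The last two rows show that
$F_1(a)=F_2(a)=0$. At most one $p_j$ is nonzero at $a$, so $\eta(a)=0$ or
$\eta'(a)=0$. One of the first two queries therefore has color $x(a)$. The third
has color $x(a)+1$, a contradiction.

\subsection{Soundness}

Assume that $\phi$ is unsatisfiable. We first prove soundness of the underlying
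three-prover game.

\begin{lemma}\label{lem:game}
Choose functionals $\beta_v\in V_v^*$ for all $v$, $\gamma_z\in U(z)^*$ for all
$z$, and $\gamma_{h,z}\in U_h(z)^*$ for all $(h,z)$. With $v=(h,\Gamma)$ and $z$
drawn as in Step 1, the probability that
\[
\beta_v(1)=1,\qquad\wt_h(\beta_v)\le\lambda/4,\qquad
\beta_v|_{U(z)}=\gamma_z,\qquad\beta_v|_{U_h(z)}=\gamma_{h,z}
\]
all hold is at most $(3t+1)\eps$.
\end{lemma}
\begin{proof}
Let $g(z)\in\F_q$ be the first coordinate determined by $\gamma_z$. Let $f^h(z)$
be the value of $\gamma_{h,z}$ at $z$, with its first coordinate replaced by
$g(z)$. The last two conditions imply that $\beta_v$ has value $f^h(z)$ at $z$.
Apply Theorem~\ref{thm:decode} for each $h$. Outside an event of probability
$3t\eps$, these conditions imply that $\beta_v$ is explained by a valid proof
whose first component $M$ lies in $\cL(g)$. By \eqref{eq:explain}, $\psi_M$ then
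agrees with $\beta_v$ on $1,p_1,\dots,p_\lambda$. So $\psi_M$ is odd and
$\wt_h(\psi_M)\le\lambda/4$.

The list $\cL(g)$ does not depend on $h$ and has at most $L$ members. By
Theorem~\ref{thm:weight} and \eqref{eq:lambda}, the probability that it contains
such an $M$ is at most $\eps$.
\end{proof}

Next we study the noise. Fix $v$ and $A\subseteq V_v$. For
$J\subseteq[\lambda]$, let $T_JA(x)$ be the density of $A$ in the coset
$x+\spn\{p_j:j\in J\}$. Define
\[
\Phi(x)=\E_{J,\eta,\eta'}[A(x+\eta)A(x+\eta')]=\E_J\bigl[T_JA(x)\,T_{[\lambda]\setminus J}A(x)\bigr].
\]

\begin{lemma}\label{lem:noise}
The function $\Phi:V_v\to[0,1]$ has the following properties.
\begin{enumerate}
\item For every $\delta>0$, the set $B=\{x\in A:\Phi(x)\ge\delta^2/128\}$ has
$\mu(B)\ge\mu(A)-\delta/2$.
\item $\sum_{\alpha:\,\wt_h(\alpha)>\lambda/4}\widehat\Phi(\alpha)^2\le2^{-\lambda/4}$.
\end{enumerate}
\end{lemma}
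\begin{proof}
For fixed $J$, the points of $A$ that lie in cosets where $A$ has density below
$\delta/8$ form a set of density at most $\delta/8$. Call $(x,J)$ \emph{bad} if
$x\in A$ and one of $T_JA(x)$ and $T_{[\lambda]\setminus J}A(x)$ is below
$\delta/8$. A uniform pair is bad with probability at most $\delta/4$. If
$x\in A\setminus B$, then $(x,J)$ is bad for at least half of all $J$. Hence
$\mu(A\setminus B)\le\delta/2$.

For $S\subseteq[\lambda]$, let $A^S$ be the sum of the terms
$\widehat A(\alpha)\chi_\alpha$ with $\{j:\alpha(p_j)=1\}=S$, and define
$\Phi^S$ likewise. Then $T_JA=\sum_{S\cap J=\emptyset}A^S$. The probability that
$S'\cap J=\emptyset$ and $S''\subseteq J$ is $2^{-|S'|-|S''|}$ if $S'$ and $S''$
are disjoint, and $0$ otherwise. Therefore
\[
\Phi^S=2^{-|S|}\sum_{S'\subseteq S}A^{S'}A^{S\setminus S'} .
\]
By Cauchy--Schwarz, at every point $x$,
\[
\sum_{|S|>\lambda/4}\Phi^S(x)^2
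\le\sum_{|S|>\lambda/4}2^{-|S|}\sum_{S'\subseteq S}A^{S'}(x)^2A^{S\setminus S'}(x)^2
\le2^{-\lambda/4}\Bigl(\sum_SA^S(x)^2\Bigr)^2 .
\]
The numbers $A^S(x)$ are the Fourier coefficients of the $\bool$-valued function
$u\mapsto A(x+\sum_ju_jp_j)$ on $\F_2^\lambda$, so their squares sum to at most
$1$. Averaging over $x$ proves the second claim.
\end{proof}

By Lemma~\ref{lem:hyper}, the following completes the proof of
Theorem~\ref{thm:seven}.

\begin{lemma}
Every independent family $(A_v)$ has $\E_v\mu(A_v)<2^{-k}$.
\end{lemma}
\begin{proof}
Let $\delta=2^{-k}$ and suppose that $\E_v\mu(A_v)\ge\delta$. Let $\Phi_v$ and
$B_v$ be as in Lemma~\ref{lem:noise}. For $i\in\F_2$, put
\[
\Theta_i=\E\bigl[(A_v*\Phi_v)(F_1+F_2+i)\cdot(A_{v_1}*A_{v_1})(F_1)\cdot(A_{v_2}*A_{v_2})(F_2)\bigr].
\]
The number $\Theta_1$ is the probability that all seven queries fall in the
family, so $\Theta_1=0$. We show that $\Theta_0$ is large, and then that it is
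close to $\Theta_1$.

We have $A_v\ge B_v$ and $\Phi_v\ge(\delta^2/128)B_v$ pointwise. Substitute
these bounds and expand $B_v*B_v$ in characters. By \eqref{eq:proj}, all
resulting terms are nonnegative. Keeping only the trivial characters,
\[
\Theta_0\ge\frac{\delta^2}{128}\,\E\bigl[\mu(B_v)^2\mu(B_{v_1})^2\mu(B_{v_2})^2\bigr].
\]
Let $\kappa_{h,z}=\E[\mu(B_v)^2\mid h,z]$ and $\kappa_z=\E_h\kappa_{h,z}$. Since
$h$ and $z$ are independent, the last expectation equals
$\E[\kappa_{h,z}^2\kappa_z]$. By Jensen's inequality,
\[
\E[\kappa_{h,z}^2\kappa_z]\ge\E[\kappa_z^3]\ge\bigl(\E_v\mu(B_v)\bigr)^6\ge(\delta/2)^6 .
\]
Thus $\Theta_0\ge2^{-13}\delta^8$.

Expanding $A_v*\Phi_v$ and using \eqref{eq:proj}, we also have
\[
\Theta_0-\Theta_1=2\E_{v,z,v_1,v_2}\ \sum_{\alpha\in V_v^*:\,\alpha(1)=1}
\widehat A_v(\alpha)\widehat\Phi_v(\alpha)\,\pi_1(\alpha)\pi_2(\alpha),
\]
where
\[
\pi_1(\alpha)=\sum_{\beta|_{U(z)}=\alpha|_{U(z)}}\widehat A_{v_1}(\beta)^2,\qquad
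\pi_2(\alpha)=\sum_{\beta|_{U_h(z)}=\alpha|_{U_h(z)}}\widehat A_{v_2}(\beta)^2 .
\]
Both $\pi_1$ and $\pi_2$ lie in $[0,1]$. By Cauchy--Schwarz,
Lemma~\ref{lem:noise} and \eqref{eq:lambda}, the terms with
$\wt_h(\alpha)>\lambda/4$ contribute at most $2^{-\lambda/8}\le\eps$ to the sum.

For the other terms, make the following independent random choices.
\begin{itemize}
\item For each $v$, choose $\beta_v$ so that it equals each $\alpha$ with
probability at least $|\widehat A_v(\alpha)\widehat\Phi_v(\alpha)|$. These
numbers sum to at most $1$ by Cauchy--Schwarz.
\item For each $z$, sample $v_1$ given $z$, and let $\gamma_z$ be the
restriction to $U(z)$ of a spectral sample from $A_{v_1}$.
\item For each $(h,z)$, sample $v_2$ given $(h,z)$, and let $\gamma_{h,z}$ be
the restriction to $U_h(z)$ of a spectral sample from $A_{v_2}$.
\end{itemize}
The expected total of the terms with $\wt_h(\alpha)\le\lambda/4$ is at most the
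probability of the event in Lemma~\ref{lem:game}, and so at most $(3t+1)\eps$.
Altogether,
\[
2^{-13}2^{-8k}\le\Theta_0-\Theta_1\le(6t+4)\,2^{-10k}.
\]
This is false for large $n$, since $2^{2k}\ge n^2$ and $t=O(\log^3n)$.
\end{proof}

\section{Hardness for $4$-Uniform Hypergraphs}\label{sec:four}

\begin{theorem}\label{thm:fourred}
The statement of Theorem~\ref{thm:seven} holds for every fixed $r\ge4$ if the
bound on the running time and the number of vertices is replaced by
$2^{k^3(\log n)^c}$.
\end{theorem}

Theorem~\ref{thm:four} follows by taking $k=\lceil(\log n)^b\rceil$ with $b$
large, since then $\log N\le k^{3+c/b}$.

Let $e=\lceil2\log n\rceil$ and $D=4e$. Let $\mathcal S$ be a $1/4$-biased
multiset in $\Pd e$, and choose an even $m=O(\log^2n)$ with
$2^{m/2}>\max(|\mathcal S|,\dim\Pd D)$. Use Section~\ref{sec:outer} with
\[
\kappa=t\log L+10k,\qquad T=32\kappa+2,
\]
and let $q$ be the least power of $2$ satisfying \eqref{eq:q} and
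$q\ge m2^{2\kappa}$. Then $\kappa$ and $\log q$ are $O(mk)$. In particular,
$\kappa\le n^2\le2^e$.

Let $G(\nu)$ be a multilinear polynomial in $m/2$ variables, with coefficients
in $\Pd{3e}\otimes\F_q$, whose values on $\bool^{m/2}$ are monomials of degree
at most $3e$ and include all such monomials. We arrange that $G(0)=1$. List the
elements of $\mathcal S$ as $g_\sigma$, for $\sigma$ in a set
$\Sigma\subseteq\bool^{m/2}\setminus\{0\}$. Put $g_0=1$, and $g_\sigma=0$ for
the remaining $\sigma$. There is a single query polynomial $E(\sigma,\nu)$,
defined by
\[
E(\sigma,\nu)=g_\sigma\,G(\nu)\qquad\text{for }\sigma\in\bool^{m/2}.
\]

A table index $v$ consists of $\sigma_1,\dots,\sigma_{32\kappa}\in\Sigma$, a
point $\nu\in\F_q^{m/2}$, and a surface $\Gamma$. With $\sigma_0=0$, the marked
points of $\Gamma$ are the origin and the points with $\tau=(\sigma_i,\nu)$ and
$\xi=0$, for $0\le i\le32\kappa$. Put
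\[
V_v=V_E(\Gamma)\subseteq\cM_{4e},\qquad
Y_v=\spn\{g_{\sigma_i}:0\le i\le32\kappa\}\subseteq\Pd e .
\]
The marked points ensure that $V_v$ contains $1$ and the bits of $yG(\nu)$ for
every $y\in Y_v$. Note also that $1\in Y_v$. Multiplication is well defined as a
map $\Pd e\times\cM_{4e}\to\cM_{5e}$. The table of $v$ is
\[
W_v=\spn\{yF:y\in Y_v,\ F\in V_v\}\subseteq\cM_{5e}.
\]
For $F\in V_v$, we write $F$ also for $1\cdot F\in W_v$. Let
$U_z=U_E(z)+\spn\{1\}$. The test is as follows.
\begin{enumerate}
\item Pick $v$ uniformly, and a random point $z$ of its surface. Independently
pick $v'$ from the distribution of $v$ conditioned on $z$.
\item Pick uniform $F\in U_z$, $y\in Y_v$, $y'\in Y_{v'}$, $x\in W_v$ and
$x'\in W_{v'}$.
\item Query the four positions
\[
(v,\,x),\quad(v,\,x+1+yF),\quad(v',\,x'),\quad(v',\,x'+1+y'(F+1)).
\]
\end{enumerate}
By \eqref{eq:dim}, $\dim W_v\le(32\kappa+1)\dim V_v=k^3(\log n)^{O(1)}$. There
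are $2^{O(m\kappa)}q^{O(m)}$ tables. So Lemma~\ref{lem:hyper} gives a hypergraph
within the required size and time bounds.

\subsection{Completeness}

Let $a$ satisfy $\phi$, and give $(v,x)$ the color $x(a)$. If $F(a)=0$, the
first two queries have different colors. If $F(a)=1$, the last two do.

\subsection{Soundness}

Assume that $\phi$ is unsatisfiable. For a functional $\beta$ defined on $V_v$,
let $\rk_v(\beta)$ be the rank of the $\F_2$-linear map
\[
Y_v\to\F_q,\qquad y\mapsto\beta(yG(\nu)).
\]

\begin{lemma}\label{lem:rank}
Every odd pseudo-assignment $\psi$ of degree $4e$ satisfies
$\Pr_v[\rk_v(\psi)<\kappa]\le2\cdot2^{-\kappa}$.
\end{lemma}
\begin{proof}
For $y\in\Pd e$, let $\Lambda(y)$ be the multilinear polynomial
$\psi(yG(\cdot))$. Its values on the cube determine $\psi(yg)$ for every
$g\in\Pd{3e}$. By Lemma~\ref{lem:split}, applied to the live function $1$, the
$\F_2$-linear map $\Lambda$ has rank at least $2^e\ge\kappa$.

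Reveal $\sigma_1,\sigma_2,\dots$ one at a time. While the polynomials
$\Lambda(g_{\sigma_i})$ seen so far span an $\F_2$-space of dimension less than
$\kappa$, the preimage of that space lies in a hyperplane of $\Pd e$. The next
choice then increases the dimension with probability at least $3/8$. Count a
trial as a success if it increases the dimension or if the dimension is already
at least $\kappa$. By \eqref{eq:hoeffding}, except with probability
$2^{-\kappa}$ we obtain $\kappa$ polynomials that are linearly independent over
$\F_2$. Each of their nonzero $\F_2$-combinations vanishes at $\nu$ with
probability at most $m/q$. So their values at $\nu$ are independent as well,
except with probability $2^\kappa m/q\le2^{-\kappa}$.
\end{proof}

For $\alpha\in W_v^*$ and $y\in Y_v$, define $\alpha_y\in V_v^*$ by
$\alpha_y(F)=\alpha(yF)$. The set $K_\alpha=\{\alpha_y:y\in Y_v\}$ is a linear
space. For $y,y'\in Y_v$, commutativity of multiplication gives
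\[
\alpha_y(y'G(\nu))=\alpha_{y'}(yG(\nu)).
\]
As a function of $y'$, the right side depends only on $\alpha_{y'}$, and
linearly so. Hence
\begin{equation}\label{eq:rank}
\rk_v(\beta)\le\dim K_\alpha\qquad\text{for all }\beta\in K_\alpha .
\end{equation}

\begin{lemma}\label{lem:game4}
Choose $\alpha^v\in W_v^*$ for all $v$ and $\gamma_z\in U_z^*$ for all $z$. Draw
$(v,z)$ as in Step 1, and let $\beta$ be uniform in $K_{\alpha^v}$. Then
\[
\Pr[\beta(1)=1\text{ and }\beta|_{U_z}=\gamma_z]\le(3t+3)\eps .
\]
\end{lemma}
\begin{proof}
Let $f(z)$ be the value of $\gamma_z$ at $z$. By Theorem~\ref{thm:decode},
outside an event of probability $3t\eps$, the stated event implies that $\beta$
is odd and is explained by some member of $\cL_E(f)$.

Fix $\Pi=(M,\dots)\in\cL_E(f)$. If $\Pi$ explains an odd $\beta$, then
\eqref{eq:explain} at the marked points shows that $\psi_M$ is odd and that
$\rk_v(\beta)=\rk_v(\psi_M)$. We may therefore assume that $\psi_M$ is odd. By
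Lemma~\ref{lem:rank}, $\rk_v(\psi_M)\ge\kappa$ except with probability
$2\cdot2^{-\kappa}$. Fix such a $v$. If $\dim K_{\alpha^v}<\kappa$, then by
\eqref{eq:rank} the proof $\Pi$ explains no member of $K_{\alpha^v}$. Otherwise
it explains at most one, which is drawn with probability at most $2^{-\kappa}$.
A union bound over $\Pi$ gives $L^t\cdot3\cdot2^{-\kappa}=3\eps$.
\end{proof}

By Lemma~\ref{lem:hyper}, the following completes the proof of
Theorem~\ref{thm:fourred}.

\begin{lemma}
Every independent family $(A_v)$ for this test has $\E_v\mu(A_v)<2^{-k}$.
\end{lemma}
\begin{proof}
Suppose that $\E_v\mu(A_v)\ge\delta=2^{-k}$. For $F\in U_z$, put
\[
\rho_{v,z}(F)=\E_{x,y}[A_v(x)A_v(x+1+yF)],\qquad
\rho_z(F)=\E[\rho_{v,z}(F)\mid z].
\]
Since the family is independent,
\[
0=\E_z\E_{F\in U_z}[\rho_z(F)\rho_z(F+1)]
=\E_z\sum_{\gamma\in U_z^*}(-1)^{\gamma(1)}\widehat\rho_z(\gamma)^2 .
\]
Consequently
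\begin{equation}\label{eq:odd}
\E_z\sum_{\gamma:\,\gamma(1)=1}\widehat\rho_z(\gamma)^2\ge\E_z\widehat\rho_z(0)^2 .
\end{equation}

We first bound the right side from below. Fix $v$, $z$ and $F$, and let
$B_F=\{x\in A_v:x+1+F\in A_v\}$. Since $1\in Y_v$, we may replace $y$ by $y+1$
in the definition of $\rho_{v,z}$. This gives
\[
\rho_{v,z}(F)=\E_{x,y}[A_v(x)A_v(x+yF+1+F)]
\ge\E_{x,y}[B_F(x)B_F(x+yF)]\ge\mu(B_F)^2 ,
\]
where the last step uses \eqref{eq:proj} and the fact that $yF$ is uniform in a
subspace of $W_v$. When $F$ is uniform in $U_z$, the element $1+F$ is also
uniform in a subspace, so $\E_F\mu(B_F)\ge\mu(A_v)^2$. By Jensen's inequality,
$\E_z\widehat\rho_z(0)\ge\E_v\mu(A_v)^4\ge\delta^4$. The right side of
\eqref{eq:odd} is therefore at least $\delta^8$.

For the left side, expand
\[
\rho_{v,z}(F)=\sum_{\alpha\in W_v^*}(-1)^{\alpha(1)}\widehat A_v(\alpha)^2\,
\E_{\beta\in K_\alpha}(-1)^{\beta(F)} .
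\]
Let $\alpha^v$ be a spectral sample from $A_v$, let $\beta$ be uniform in
$K_{\alpha^v}$, and put $\pi_z(\gamma)=\Pr[\beta|_{U_z}=\gamma\mid z]$. The
expansion shows that $|\widehat\rho_z(\gamma)|\le\pi_z(\gamma)$. Now draw each
$\gamma_z$ from $\pi_z$, independently of everything else. The left side of
\eqref{eq:odd} is at most
\[
\E_z\sum_{\gamma:\,\gamma(1)=1}\pi_z(\gamma)^2
=\Pr[\beta(1)=1\text{ and }\beta|_{U_z}=\gamma_z]\le(3t+3)\eps,
\]
by Lemma~\ref{lem:game4}. Thus $2^{-8k}\le(3t+3)2^{-10k}$, which is false for
large $n$.
\end{proof}

\end{document}
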